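\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ee}{\mathbf e}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sysg}{sysg}
\DeclareMathOperator{\area}{area}

\title{An effective surface subgroup theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ be a closed hyperbolic manifold of dimension $n\geq3$. By theorems of Kahn--Markovi\'c, Hamenst\"adt and Kahn--Rao, $M$ contains nearly geodesic closed surfaces. We ask how large the genus of such a surface has to be. We show that there is one whose genus is at most the volume of $M$ times a polynomial in the logarithm of the volume, the inverse of the injectivity radius, and the inverse of the accuracy. The polynomial depends only on $n$. Thus the least genus of a surface subgroup is at most almost linear in the volume when the injectivity radius is bounded below, and at most polynomial in the volume for every $M$ when $n\geq4$. No spectral gap is assumed, and the proof does not use mixing.
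\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Main Results}
For a closed hyperbolic manifold $M$ of dimension $n\geq3$, let $\sysg(M)$ be the least genus $g\geq2$ of a closed orientable surface whose fundamental group embeds in $\pi_1(M)$. This number is finite. That was proved by Kahn and Markovi\'c \cite{KM} for $n=3$, by Hamenst\"adt \cite{Ham} for odd $n$, and by Kahn and Rao \cite{KR} for even $n$; see \cite{KLM} for other Lie groups. Belolipetsky \cite{Bel} bounded it from below. Along the congruence towers of compact arithmetic $3$-manifolds that he considered, $\sysg(M)\geq\vol(M)^{1/3-o(1)}$.

We treat the problem of bounding $\sysg(M)$ from above. The known constructions glue pants whose cuffs are longer than the mixing time of the frame flow, and the number of pants is exponential in the cuff length. In the setting of the Ehrenpreis conjecture \cite{KME}, Luo \cite{Luo} showed how to control the number of pants that are used. The resulting exponent depends on the two surfaces, in particular on their spectral gaps. For a bound in terms of volume this is a serious loss, since the spectral gap can tend to zero while the injectivity radius stays bounded below. To our knowledge, no bound on $\sysg(M)$ that is polynomial in the volume was known. We prove an almost linear one.

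\begin{theorem}[Effective Surface Subgroup]\label{main}
For every $n\geq3$ there is a constant $k=k(n)$ with the following property. Let $M$ be a closed hyperbolic $n$-manifold, let $r=\min\{1,\inj(M)\}$, and let $0<\ep_0\leq1/2$. Then there are a closed orientable hyperbolic surface $\Sigma$ of genus at most
\[
\vol(M)\left(\frac{\log(2+\vol(M))}{\ep_0\,r}\right)^k,
\]
an injective homomorphism $\pi_1(\Sigma)\to\pi_1(M)$, and an equivariant map $f:\HH^2\to\HH^n$ such that for all $p,q\in\HH^2$
\[
(1-\ep_0)d(p,q)-\ep_0\leq d(f(p),f(q))\leq(1+\ep_0)d(p,q)+\ep_0 .
\]
\end{theorem}

For $n\geq4$, Reznikov \cite{Rez} proved that $\inj(M)\geq c\vol(M)^{-k'}$, with $c,k'>0$ depending only on $n$. This gives the second part of the following corollary.

\begin{corollary}
Let $M$ be a closed hyperbolic $n$-manifold.
\begin{enumerate}
\item If $n\geq3$ and $\inj(M)\geq r>0$, then
\[\sysg(M)\leq C(n,r)\vol(M)\log^{k(n)}(2+\vol(M)).\]
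\item If $n\geq4$, then $\sysg(M)\leq C(n)\vol(M)^{C(n)}$.
\end{enumerate}
\end{corollary}

By Belolipetsky's theorem, a power of the volume is needed in the first part when $n=3$. We do not determine the best power, which lies between $1/3$ and $1$. We also do not remove the dependence on the injectivity radius in dimension three.

\subsection{Surfaces with a flat field}
Throughout, $C$ and $c$ are positive constants that depend only on $n$ and may change from line to line. The notation $O(\cdot)$ and the word ``bounded'' refer to such constants.

Passing to a double cover, we assume that $M=\Gamma\backslash\HH^n$ is oriented. Put $V=\vol(M)$. We identify $G=SO^+(n,1)$ with the space of positive orthonormal frames $(e_1,\dots,e_n)$ of $\HH^n$, and put $X=\Gamma\backslash G$. We fix a left-invariant Riemannian metric on $G$ that is also right-invariant under $SO(n)$. Right multiplication by a bounded element distorts distances by a bounded factor.

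The following act on frames from the right:
\begin{itemize}
\item the geodesic flow $a_t$ in the direction $e_1$, and its centralizer $L\cong\RR\times SO(n-1)$;
\item the rotation $k_\theta\in L$ of the plane $(e_2,e_3)$;
\item the involution $w$ that reverses $e_1$ and $e_3$;
\item the group $Z\cong SO(n-2)$ of rotations of $e_3,\dots,e_n$.
\end{itemize}
Then $Y=X/Z$ is the space of orthonormal $2$-frames of $M$. We use the same letter for a point of $X$ and its image in $Y$.

Let $H$ be the isometry group of the plane $\HH^2$ tangent to $(e_1,e_2)$. We embed $H$ in $G$ by letting the elements that reverse orientation also reverse $e_3$. Then $H$ normalizes $Z$, so it acts on $Y$. The elements $w$ and $k_\pi$ are the reflections in $H$ that reverse $e_1$ and $e_2$, respectively.

\begin{definition}[Flat field]
Let $\Sigma$ be a hyperbolic surface, possibly with geodesic boundary. A \emph{field} on $\Sigma$ is a map $\Phi$ from the orthonormal frames of $\Sigma$ to $Y$ that commutes with $O(2)$. It need not be continuous. The field is \emph{$\eta$-flat} if
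\[d(\Phi(ua_t),\Phi(u)a_t)\leq\eta\]
whenever $|t|\leq1$ and the geodesic segment from $u$ to $ua_t$ lies in $\Sigma$. The \emph{position} of a point of $\Sigma$ is the base point in $M$ of $\Phi(u)$, for any frame $u$ at that point.
\end{definition}

We measure everything by a single parameter $\ep$. We always assume that $\ep$ is smaller than a constant depending on $n$, and that
\begin{equation}\label{standing}
\inj(M)\geq\sqrt\ep,\qquad V\leq e^{1/\ep}.
\end{equation}
Sections 2--7 prove the following theorem.

\begin{theorem}\label{main2}
There is a closed hyperbolic surface of area at most $V\ep^{-C}$ that carries a $C\ep$-flat field.
\end{theorem}

\subsection{Flat surfaces are essential}
\begin{lemma}[Criterion]\label{criterion}
Let $\Sigma$ be a closed connected hyperbolic surface with an $\eta$-flat field, where $\eta\leq c\min\{1,\inj(M)\}$. Then there are an injective homomorphism $\pi_1(\Sigma)\to\Gamma$ and an equivariant map $f:\HH^2\to\HH^n$ such that
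\[|d(f(p),f(q))-d(p,q)|\leq C\eta\,(d(p,q)+1).\]
\end{lemma}
\begin{proof}
Pull the field back to $\HH^2$. Choose a lift to $G/Z$ of its values at a point $p$. This determines a unique lift at each point within distance $1$ of $p$ for which the flatness inequality holds in $G/Z$. If we continue a lift around a triangle with sides at most $1$, it returns changed by an element of $\Gamma$ that moves some point by $O(\eta)$. That element is trivial. Hence the field has a global lift, which is equivariant under a homomorphism $\pi_1(\Sigma)\to\Gamma$. Let $f(p)$ be the base point of the lift at $p$.

The estimate is immediate if $d(p,q)\leq1$. Otherwise divide $[p,q]$ into equal steps of length between $1/2$ and $1$, and join the images of the division points by geodesics. We get a broken geodesic whose segments have the lengths of the steps up to $O(\eta)$, and whose bending angles are $O(\eta)$. Let $\varphi$ be the angle between this path and the direction away from $f(p)$. Along a segment $\varphi'\leq-\sin\varphi$, and at a corner $\varphi$ grows by $O(\eta)$. Thus $\varphi=O(\eta)$ throughout. The distance from $f(p)$ grows at the rate $\cos\varphi$, which proves the estimate. It follows that the homomorphism has finite kernel, so it is injective.
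\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $P=\log(2+V)/(\ep_0r)$. Then $P\geq2\log2>1$. If $\ep=P^{-k'}$ with $k'=k'(n)$ large, then $\ep$ is as small as required, \eqref{standing} holds, and $\ep/\ep_0$ is as small as we like. Take a component of the surface in Theorem \ref{main2}, and pass to its orientation cover if necessary. Its genus is at most $V\ep^{-C}=VP^{Ck'}$. Lemma \ref{criterion} gives the homomorphism and the map $f$. \qed

\subsection{Outline of the paper}
Our scheme resembles that of \cite{Luo}. One starts with an evenly distributed, or almost evenly distributed, family of pieces. The correction is built from auxiliary elements chosen at random, so that it is \emph{semirandom}: its density with respect to the natural measure is bounded by a power of $1/\ep$. It can therefore be subtracted without destroying positivity. Finally, following \cite{Luo}, the real weights are replaced by weights with controlled denominators. To make this independent of the spectral gap, we use ideal triangles in place of pants, since their natural measure is exactly evenly distributed.

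\begin{enumerate}
\item In Section 2 we deduce Theorem \ref{main2} from the Almost Closed Surface Theorem. That theorem provides a surface which contains, in its interior, rotated copies of each of its boundary curves.
\item Section 3 contains preliminaries, and Section 4 introduces good triangles.
\item In Section 5 we construct a finite family of standard curves, and show how to convert any boundary into standard curves.
\item In Section 6 we place semirandom strips along the standard curves, and glue them together with good triangles into a surface with very little boundary. Section 7 completes the proof.
\end{enumerate}

Several ingredients are borrowed. Matching pieces by the cells of a fine partition comes from Bowen's work on free groups \cite{Bow}. Decorated ideal triangles are due to Penner \cite{Pen}, and random ideal triangles were used to build covers in \cite{KMW}. Our wheels are a form of the hamster wheels of Kahn and Wright \cite{KW}. Cutting along a sparse set and then completing the surface is the strategy of \cite{LLM}. The strips play the role that absorbers play in combinatorics.

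\section{Constructing closed surfaces}
In this section we prove Theorem \ref{main2}, assuming Theorem \ref{almost} below. Put $J=\lceil1/\ep\rceil$ and $\theta_i=i\pi/J$.

\subsection{The Almost Closed Surface Theorem}
\begin{definition}
Let $y:\RR/\Lambda\ZZ\to X$ be a map, and let $\beta$ be a closed geodesic of length $\Lambda$ in a surface with a field $\Phi$. We say that $\beta$ \emph{follows} $y$ if there are a unit speed parametrization of $\beta$ and a side of $\beta$ such that
\[d(\Phi(u(s)),y(s))\leq C\ep\quad\text{in $Y$, for all }s.\]
Here $u(s)$ consists of $\beta'(s)$ and the unit normal pointing to the chosen side. For a boundary curve, the chosen side must be the inward one.
\end{definition}

\begin{theorem}[Almost Closed Surface]\label{almost}
There are a number $\Lambda>0$, a finite family $\mathcal Y$ of maps $\RR/\Lambda\ZZ\to X$, and a nonempty compact hyperbolic surface $W$ with geodesic boundary and a $C\ep$-flat field, with the following properties.
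\begin{enumerate}
\item The area of $W$ is at most $V\ep^{-C}$.
\item Each boundary curve of $W$ is assigned an element $y\in\mathcal Y$ which it follows. Let $N_y$ be the number of curves assigned to $y$.
\item For each $y\in\mathcal Y$ and $0<i<J$, there are $N_y$ simple closed geodesics in $W$ that follow $yk_{\theta_i}$. All these geodesics have embedded and pairwise disjoint collars of width $c$ in the interior of $W$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{main2}}
Take two copies of $W$. Let $\beta$ be a boundary curve of the first copy, assigned to $y$, and let $\beta'$ be the same curve in the second copy. Reserve for $\beta$ geodesics $\gamma_1,\dots,\gamma_{J-1}$ in the first copy, where $\gamma_i$ follows $yk_{\theta_i}$. By property (3), different curves $\beta$ can use different geodesics.

Cutting along $\gamma_i$ creates boundary curves $\gamma_i^+$ and $\gamma_i^-$, which follow $yk_{\theta_i}$ and $yk_{\theta_i+\pi}$. Put $\gamma_0^+=\beta$ and $\gamma_J^-=\beta'$. These satisfy the same description, because $\theta_J+\pi=2\pi$. For $0\leq i<J$, glue $\gamma_i^+$ to $\gamma_{i+1}^-$, matching the parameters. Doing this for every $\beta$ gives a closed hyperbolic surface of area $2\area(W)$.

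The gluing identifies the inward frame of $\gamma_i^+$ with the inward frame of $\gamma_{i+1}^-$ multiplied by $k_\pi$. The two values of the field at this frame are within $C\ep$ of $y(s)k_{\theta_i}$ and $y(s)k_{\theta_{i+1}}$. So they differ by $O(\ep)$, and we keep either one.

Every gluing curve has, on at least one side, a half-collar of width $c$ that meets no other gluing curve. Hence a segment of length $1$ crosses boundedly many gluing curves. The field is therefore $C\ep$-flat. \qed

\section{Preliminaries}
In this section we record two elementary facts about random choices, and then construct the geodesic loops that are used in Section 5.

\subsection{Congestion and rounding}
The \emph{congestion} of a family of paths in $M$ or $X$ is the supremum, over unit balls of $M$, of the total time that the paths spend in or over the ball. A ball of bounded radius is covered by boundedly many unit balls. So moving the paths by a bounded distance changes the congestion by a bounded factor.

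\begin{lemma}[Random Paths]\label{random}
Consider finitely many independent random families of paths, each of total duration at most $B$. Suppose that the expected total time spent in any unit ball is at most $E$. Then, with probability at least $1-e^{-1/\ep}$, their union has congestion at most $C(E+B/\ep)$.
\end{lemma}
\begin{proof}
If $U$ is the time spent in a given ball, then $\mathbb E\,e^{U/B}\leq e^{2E/B}$. Thus $U\geq2E+3B/\ep$ has probability at most $e^{-3/\ep}$. By \eqref{standing}, $M$ has a $1/2$-dense, $1/2$-separated subset with at most $V\ep^{-C}\leq e^{2/\ep}$ points. It suffices to test the unit balls around these points.
\end{proof}

The next lemma is the rounding theorem of Beck and Fiala \cite{BF}. It takes the place of the effectively random elements of \cite{Luo}.

\begin{lemma}[Rounding]\label{round}
Let $\nu$ be a finite measure on a space $\Omega$. Let $v:\Omega\to\ZZ_{\geq0}^d$ be measurable, with $\|v\|_1\leq t$ everywhere. Then there is a finite multiset $\Omega'$ of points of $\Omega$ such that
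\[\Big\|\sum_{\omega\in\Omega'}v(\omega)-\int v\,d\nu\Big\|_\infty\leq t.\]
\end{lemma}
\begin{proof}
The map $v$ takes finitely many values $v_i$, with weights $w_i$. Call an index floating if $w_i$ is not an integer. Call a coordinate heavy if its sum over the floating $v_i$ exceeds $t$. If there are floating indices, they outnumber the heavy coordinates. So we can vary the floating weights linearly, keeping the heavy coordinates of $\sum w_iv_i$ fixed, until one more weight becomes an integer. Repeat this. Each weight moves by less than $1$ in total, so a coordinate changes by at most $t$ after it stops being heavy.
\end{proof}

\subsection{The Connection Lemma}
Let $\ell_0=2\operatorname{arccosh}(3/2)$, the length of the shortest closed geodesic on the modular surface. Let $\Lambda$ be the least multiple of $\ell_0$ exceeding $2\ep^{-4}$, and put $R=\Lambda/2$. Let $\chi$ be the continuous function that equals $0$ for $t\leq-R/6$, equals $1$ for $t\geq R/6$, and is linear in between.

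Fix a maximal $\ep$-separated subset of $X$, and call its elements \emph{ports}. At most $\ep^{-C}$ ports lie over any unit ball.

\begin{lemma}[Connection Lemma]\label{connection}
For each port $x$ one can choose a path
\[x(t)=x'a_{t+R/2}\exp(\chi(t)\xi),\qquad x'\in X,\quad\xi\in\operatorname{Lie}(L),\quad|\xi|\leq C/\ep,\]
with $d(x(-R/2),x)\leq C\ep$ and $d(x(R/2),xw)\leq C\ep$. The choice can be made so that the restrictions of these paths to $[-R/2,R/2]$ have congestion at most $\ep^{-C}$.
\end{lemma}
\begin{proof}
Lift $x$ to a frame with base point $o\in\HH^n$ and first vector $v_0$. Let $U$ be the $\ep$-ball about $v_0$ in $T^1\HH^n$, with normalized Liouville measure. For $v\in U$, let $p(v)$ be the point reached by $v$ at time $R/2$.

Partition $M$ into $N\leq V\ep^{-C}$ sets of diameter at most $1$. Choose $v\in U$ at random. Then choose $v'\in U$ at random, conditioned on $p(v')$ and $p(v)$ lying over the same set. Both $v$ and $v'$ are uniformly distributed. Choose $\gamma\in\Gamma$ measurably with $d(p(v),\gamma p(v'))\leq1$. Put $h=2/\ep$, and call the pair degenerate if $d(o,\gamma o)\leq R-2h$.

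Fix $v$. In a degenerate pair, $\gamma o$ is at distance $R/2+O(1)$ from $p(v)$. Seen from $p(v)$, it makes an angle $O(e^{-h})$ with $o$. By a volume count there are at most $\ep^{-C}e^{(n-1)(R/2-h)}$ such elements $\gamma$. For each of them, the vectors $v'\in U$ with $d(p(v),\gamma p(v'))\leq1$ have measure at most $\ep^{-C}e^{-(n-1)R/2}$. So the degenerate $v'$ have measure at most $\ep^{-C}e^{-(n-1)h}$. Summing over the sets of the partition, the probability of degeneracy is at most $N\ep^{-C}e^{-(n-1)h}$. By \eqref{standing} this is less than $1/2$.

Condition on the pair being nondegenerate. The segment $[o,\gamma o]$ then has length $R+O(1/\ep)$. The triangle with vertices $o$, $p(v)$, $\gamma o$ has angles $O(e^{h-R/2})$ at $o$ and $\gamma o$. Hence the segment starts in a direction $O(\ep)$-close to $v_0$, and ends in a direction $O(\ep)$-close to $-\gamma v_0$. Let $x'$ be a frame $O(\ep)$-close to $x$ that is tangent to the segment at $o$. Since $SO(n-1)$ is connected, there is $\xi$ with $|\xi|\leq C/\ep$ such that $x'a_R\exp\xi$ is $O(\ep)$-close to $xw$. The base point of $x(t)$ runs along the segment with speed $1+O(\ep^3)$.

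The two halves of the segment stay a bounded distance from the geodesics of $v$ and $\gamma v'$. The sum over all ports of the laws of $v$ and $v'$ has density at most $\ep^{-C}$ with respect to the Liouville measure of $T^1M$. That measure is invariant under the geodesic flow. So the expected total time of all segments in a unit ball is at most $\ep^{-C}R$. Choose the segments independently and apply Lemma \ref{random}.
\end{proof}

The paths are exact orbits of the flow outside $[-R/6,R/6]$. For all $t$ they satisfy
\begin{equation}\label{noise}
d(x(t+s),x(t)a_s)\leq C\ep^3\qquad(|s|\leq1).
\end{equation}

\section{Good triangles}
In this section we define good triangles and show that their natural measure is evenly distributed. We also show that a surface made of good triangles is flat.

\subsection{Flags and good triangles}
A \emph{flag} is a horoball in $\HH^n$ together with a parallel unit vector field on its boundary. A \emph{chart} of a flag is an upper half-space model in which the horoball is the set of points of height at least $1$, and the vector field is a fixed unit vector $\ee\in\RR^{n-1}$. The group $G$ acts transitively on flags. The stabilizer $Q$ of a flag consists of the motions $z\mapsto kz+b$ of $\RR^{n-1}$ with $k\in SO(n-1)$ and $k\ee=\ee$. It is unimodular, so flags carry an invariant measure.

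Let $A,B$ be flags with distinct centers. Let $\ell(A,B)$ be the signed distance between their horoballs. Transport the vector of $A$ along the geodesic joining the centers, and let $\angle(A,B)$ be the angle between the result and the negative of the vector of $B$. Both quantities are symmetric.

In a chart of $A$, describe another flag $B$ by its center $z_B$, its Euclidean diameter $r_B$, and its vector $v_B$ at the top point. Then
\begin{equation}\label{chart}
\begin{aligned}
\ell(A,B)&=-\log r_B,&\angle(A,B)&=\operatorname{angle}(\ee,-v_B),\\
\ell(B,D)&=\log\frac{|z_B-z_D|^2}{r_Br_D},&\angle(B,D)&=\operatorname{angle}(\sigma v_B,-v_D),
\end{aligned}
\end{equation}
where $\sigma$ is the reflection in $(z_B-z_D)^\perp$.

A \emph{side} is an ordered pair $(A,B)$ with $|\ell(A,B)|<\ep$ and $\angle(A,B)<\ep$. Its \emph{reverse} is $(B,A)$. Suppose that any two of $A,B,D$ form a side. By \eqref{chart},
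\begin{equation}\label{step}
r_B,r_D=1+O(\ep),\quad v_B,v_D=-\ee+O(\ep),\quad z_D-z_B=\pm\ee+O(\ep).
\end{equation}

The Ford horodiscs of the Farey tessellation of $\HH^2$, with their boundary orientations, determine flags in $\HH^n$. Let $F_\infty,F_0,F_1$ be those at $\infty,0,1$. They are permuted cyclically by an element of $H$. The sign in \eqref{step} is $+$ exactly when $(A,B,D)$ is $O(\ep)$-close to $(F_\infty,F_0,F_1)$ after applying an element of $G$.

\begin{definition}[Good triangle]
A \emph{good triangle} is a cyclically ordered triple $(A,B,D)$ as above for which the sign is $+$. Its sides are $(A,B)$, $(B,D)$ and $(D,A)$.
\end{definition}

The invariant measure on triples of flags induces a measure $\mu$ on the $\Gamma$-orbits of good triangles. Its total mass is at most $CV$. Let $\partial\mu$ be the measure on $\Gamma$-orbits of sides obtained by taking all three sides.

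\begin{lemma}[Even Distribution]\label{even}
The measure $\partial\mu$ is invariant under reversal. Its density with respect to the invariant measure on pairs of flags lies between $\ep^C$ and $C$ at every side.
\end{lemma}
\begin{proof}
The density at $(A,B)$ is the measure of the set of flags $D$ for which $(A,B,D)$ is a good triangle. This is a $G$-invariant function, and it is bounded by \eqref{step}.

Some element of $G$ exchanges $A$ and $B$. Indeed, take the reflection that exchanges their horoballs. Compose it with the reflection that fixes the geodesic joining the centers and exchanges the two vectors. This proves the invariance.

For the lower bound, use a chart of $A$ with $z_B=0$. Define a flag $D$ by $r_D=1$, $v_D=-\ee$ and $z_D=\sqrt{r_B}\,(\ee-v_B)/|\ee-v_B|$. By \eqref{chart}, both $\ell$ and $\angle$ vanish on $(B,D)$ and $(D,A)$. So every flag within $c\ep$ of $D$ completes $(A,B)$ to a good triangle.
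\end{proof}

\subsection{The Pleating Lemma}
Let $S$ be an oriented surface obtained by gluing ideal triangles without shear, possibly leaving some sides unglued. The universal cover of a component is a convex union of Farey triangles. The triangles around one of its ideal vertices form a \emph{fan}.

Suppose that a flag is attached to each ideal vertex of the universal cover, equivariantly under a homomorphism to $\Gamma$. Map each triangle isometrically onto the ideal triangle spanned by the centers of its flags. The tangent planes of this pleated map define a field on $S$. Along an edge we use either adjacent triangle.

\begin{lemma}[Pleating]\label{pleat}
Suppose that the flags of every triangle, in counterclockwise order, form a good triangle with $2\ep$ in place of $\ep$. Then this field is $C_0\ep$-flat, where $C_0=C_0(n)$.
\end{lemma}
\begin{proof}
Put a vertex at $\infty$, so that the triangles of its fan lie over intervals $[i,i+1]$. Use a chart of its flag in $\HH^n$. If $z_i$ is the center of the flag at $i$, then $z_{i+1}-z_i=\ee+O(\ep)$ by \eqref{step}. Extend $i\mapsto z_i$ to a piecewise linear map $z$. Then
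\[z(s')-z(s)=(s'-s)\ee+O(\ep|s'-s|).\]
At a point $(s,h)$ of the fan, the field is $O(\ep)$-close to the vertical plane through $(z(s),h)$ with horizontal direction $\ee$. Two points $(s,h)$ and $(s',h')$ at distance at most $1$ satisfy $|s'-s|\leq Ch$. This proves flatness along segments that stay in one fan.

A segment of length at most $1$ either stays in a Ford horodisc or crosses boundedly many edges. In both cases it is a union of boundedly many segments that each stay in one fan.
\end{proof}

\section{The wheels and the standard curves}
In this section we convert an arbitrary boundary into curves from a fixed finite family. It is essential that this family is chosen before the surface.

\begin{lemma}[Wheel Lemma]\label{wheel}
There is a finite family $\mathcal Y$ of maps $y:\RR/\Lambda\ZZ\to X$, called standard curves, with the following properties.
\begin{enumerate}
\item We have $d(y(s+t),y(s)a_t)\leq C\ep^3$ for $|t|\leq1$, and $\mathcal Y$ has congestion at most $\ep^{-C}$.
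\item Let $S_0$ be a compact oriented hyperbolic surface with a $C_0\ep$-flat field, whose boundary curves are geodesics of length at least $1$. Then one can choose points on $\partial S_0$, called marks, with spacing between $1$ and $2$, and extend the field to a $C\ep$-flat field on a compact surface $W\supset S_0$ with geodesic boundary, so that:
\begin{enumerate}
\item the area of $W$ is $2\area(S_0)+2\pi\cdot\#\{\text{marks}\}$;
\item the boundary curves of $W$ correspond bijectively to the marks;
\item each boundary curve follows some $y\in\mathcal Y$, and $y(0)$ lies over a point at bounded distance from the position of the corresponding mark.
\end{enumerate}
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{The octagon.} For $\tau\in[1,2]$, define $R_\tau=R+O(1)$ by
\[\sinh(R_\tau/2)\sinh(\tau/2)=\cosh(\Lambda/4).\]
There is a right-angled pentagon with consecutive sides of lengths $R_\tau/2$, $\tau/2$, $\sigma_\tau$, $\Lambda/4$, $d_\tau$. Here $c\leq\sigma_\tau\leq C$ and $\sinh d_\tau=\cosh(\tau/2)/\sinh(\Lambda/4)$. Reflecting in the first and last sides gives a right-angled octagon $O_\tau$ of area $2\pi$.

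The octagon has two \emph{rim sides} of length $\tau$, four \emph{seams} of length $\sigma_\tau$, and two \emph{inner sides} of length $\Lambda/2$. The \emph{rung} is the segment of length $R_\tau$ that joins the midpoints of the rim sides. All of $O_\tau$ is within bounded distance of the rung. Let $u(t)$, for $|t|\leq R_\tau/2$, be a parallel frame whose first vector is tangent to the rung.

A port $x$ defines a field on $O_\tau$, even with values in $X$. If the base point of a frame projects to the point $t$ of the rung, write the frame as $u(t)h$ with $h\in H$, and send it to $x(t)h$. By \eqref{noise} this field is $C\ep^3$-flat. On each of the regions $t\leq-R/6$ and $t\geq R/6$ it commutes exactly with $H$.

\textbf{The wheel.} Divide a boundary curve $\beta$ of $S_0$ into $j$ arcs of equal length $\tau\in[1,2]$. Their midpoints are the marks. Glue $j$ copies of $O_\tau$ cyclically along their seams. The result has two \emph{rims} of the same length as $\beta$, and $j$ \emph{inner curves} of length $\Lambda$. Attach the first rim to $\beta$, with the rungs starting at the marks. Attach the second rim symmetrically to $\beta$ in a second copy of $S_0$, carrying the same field. Doing this for every $\beta$ gives $W$. We match each mark with the inner curve between its rung and the next one.

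Let $u_i$ be the frame at the $i$th mark formed by the outward normal and the direction of $\beta$. Choose a port $x_i$ within $\ep$ of $\Phi(u_i)a_{(R_\tau-R)/2}$ in $Y$. Give the $i$th octagon the field of $x_i$, with $u(-R_\tau/2)=u_i$. Since $wa_t=a_{-t}w$, Lemma \ref{connection} gives, in $Y$,
\[d(x_i(-R_\tau/2),\Phi(u_i))\leq C\ep,\qquad d(x_i(R_\tau/2),\Phi(u_i)w)\leq C\ep.\]
The frame $u(R_\tau/2)$ is the frame $u_iw$ of the second copy. So the field jumps by $O(\ep)$ across both rims. It also jumps by $O(\ep)$ across the seams, because the seams have bounded length and $\Phi$ is flat along $\beta$. A unit segment crosses boundedly many rims and seams. Hence the field on $W$ is $C\ep$-flat.

\textbf{Types.} Parametrize an inner curve so that it starts at the seam next to $S_0$ and runs first through the octagon with port $x_i$. Let $\zeta(s)\in X$ be the value of the field on its inward frame. The \emph{type} of the curve is $(x_i,x_{i+1},\lfloor\tau/\ep\rfloor)$.

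We claim that two curves of the same type have maps $\zeta$ that are uniformly $O(\ep)$-close. Let $s$ be arclength from the midpoint of an inner side. The distance $\rho$ to the rung and the projection $t$ satisfy
\[\sinh\rho=\sinh d_\tau\cosh s,\qquad\sinh t=\sinh s/\cosh\rho.\]
For $|s|\leq\Lambda/4$ these formulas show that $\rho$ is bounded and that $|d\rho/ds|\leq\tanh\rho\leq1-c$. They also show that $\rho$, $t$ and $d\rho/ds$ are Lipschitz functions of $\tau$, uniformly in $s$. Thus the frame of the inner side is $u(t)h$, with $h$ bounded and with $t$ and $h$ uniformly Lipschitz in $\tau$. The claim follows.

\textbf{The standard curves.} For each type that occurs for some $S_0$, choose one curve of that type. Its map $\zeta$ satisfies the inequality in (1) except across the two seams. We modify it there.

Put a seam at $s=0$. For $|s|\leq R/4$ we have $\zeta(s)=pa_s$ before the seam and $\zeta(s)=pga_s$ after it. Here $p\in X$, and $g$ is $O(\ep)$-close to $Z$. Write
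\[g=b_-\exp(\xi)\exp(\xi')\,b_+,\]
with $\xi\in\operatorname{Lie}(L)$ of size $O(\ep)$ and $\xi'\in\operatorname{Lie}(Z)$ bounded. The factors $b_\pm$ are horospherical elements of size $O(\ep)$ such that $a_{-s}b_\pm a_s\to1$ as $s\to\pm\infty$. On $[-R/4,R/4]$ replace $\zeta$ by
\[y(s)=p\,b_-a_s\exp(\lambda\xi)\exp(\lambda\xi'),\qquad\lambda=\tfrac12+2s/R.\]
In $Y$ this is $O(\ep)$-close to $\zeta$. In $X$ it makes an error $O(1/R)$ per unit time, and it agrees with $\zeta$ up to $O(e^{-R/4})$ at both ends. Do this at both seams, and put $y=\zeta$ elsewhere. These maps $y$ form $\mathcal Y$. By the claim, every inner curve follows the standard curve of its type.

The two ports of a type lie at bounded distance from each other, so each port occurs in at most $\ep^{-C}$ types. Each standard curve stays a bounded distance from the paths of its two ports. The congestion bound now follows from Lemma \ref{connection}.
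\end{proof}

\section{From semirandom strips to a surface}
In this section we build a surface out of good triangles. It contains many copies of each rotated standard curve, and has very little boundary near any point of $M$. We use the parameters
\[\kappa=\ep^a,\qquad m=\lceil\ep^{-2a}\rceil,\qquad\delta=m^{-6},\qquad K=\lceil\delta^{-b}\rceil.\]
The constants $a\geq2$ and then $b$ will be chosen large, depending only on $n$. In this section the constants $C$ and $c$ do not depend on $a$ or $b$. Since $\ep$ is small, we may assume $\log m\leq1/\ep$.

\subsection{Semirandom strips}
Position the Farey tessellation of $\HH^2$ so that $a_{\ell_0}$ is one of its symmetries. The triangles that cross the axis of $a_{\ell_0}$ form a zigzag strip. The axis stays a positive distance from the boundary of the strip. Number the Ford flags at the vertices of the strip as $E_i$, $i\in\ZZ$, so that the triangles are $\{E_i,E_{i+1},E_{i+2}\}$ and $E_{i+2}=a_{\ell_0}E_i$. Put $s_i=i\ell_0/2$ and $j=2\Lambda/\ell_0$. The flags $a_{-s_i}E_i$ take only two values.

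A \emph{kind} is a pair $(y,\theta)$ with $y\in\mathcal Y$ and $\theta\in\{\theta_1,\dots,\theta_{J-1}\}$. Lift $yk_\theta$ to a map $\tilde y:\RR\to G$ that satisfies the inequality in Lemma \ref{wheel}(1). Then $\tilde y(s+\Lambda)=\gamma\tilde y(s)$ for some $\gamma\in\Gamma$.

For $0\leq i<j$, choose $E_i'$ independently and uniformly in the $c\ep$-ball about $a_{-s_i}E_i$. Put $A_i=\tilde y(s_i)E_i'$, and extend by $A_{i+j}=\gamma A_i$. If $c$ is small, each triple $\{A_i,A_{i+1},A_{i+2}\}$ is a good triangle, in the cyclic order given by the model strip. Modulo $\gamma$ we obtain $j$ good triangles, and consecutive ones share a side exactly. We call this a random \emph{strip} of kind $(y,\theta)$.

Let $\nu$ be the sum, over all kinds, of the laws of the $j$ triangles of the random strip.

\begin{lemma}[Semirandomness]\label{semi}
We have $\nu\leq\ep^{-C_1}\mu$ for some $C_1=C_1(n)$.
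\end{lemma}
\begin{proof}
The three flags of a triangle in a strip are independent, and each has density at most $\ep^{-C}$. So the law of the $i$th triangle is at most $\ep^{-C}\mu$. It is supported on triangles whose centers are a bounded distance from the base point of $y(s_i)$. By the congestion bound in Lemma \ref{wheel}, at most $\ep^{-C}$ triples $(y,\theta,i)$ contribute near any point.
\end{proof}

Put $T=2K\ep^{-C_1}$. Then $T\mu-K\nu\geq T\mu/2$.

\subsection{Rounding and gluing}
The group $G$ acts properly on pairs of flags with distinct centers. Fix a Riemannian metric on this space that is invariant under $G$ and under reversal. The \emph{midpoint} of a side is the point halfway between its two horospheres, on the geodesic joining the centers. Its \emph{trunk} is the segment of that geodesic of length $4\log m$ centered at the midpoint.

Choose a maximal $\delta$-separated set of $\Gamma$-orbits of sides that is invariant under reversal. Its Voronoi partition gives \emph{cells} of diameter $O(\delta)$. Reversal exchanges the cells in pairs $e,\bar e$. At most $\delta^{-C}$ cells contain a side with midpoint in a given unit ball. Since $\delta$ is much smaller than $\ep$, each cell contains a ball of radius $c\delta$. Lemma \ref{even} therefore gives
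\[\partial\mu(e)=\partial\mu(\bar e)\geq\delta^C.\]

We apply Lemma \ref{round} twice. First apply it to triangles with the measure $T\mu-K\nu$, recording the number of sides in each cell. We call the resulting triangles \emph{free}. Then apply it to strips, with $K$ times the law of each kind, recording the kind and the number of sides in each cell. For large $b$ we obtain a finite family of triangles with these properties:
\begin{enumerate}
\item[(R1)] it contains at least $K/2$ strips of each kind;
\item[(R2)] each cell $e$ contains $T\partial\mu(e)+O(\Lambda)$ sides;
\item[(R3)] each cell contains at least $K\delta^C$ sides of free triangles.
\end{enumerate}

By $G$-invariance, the point of the trunk with a given parameter is uniformly distributed in $M$ under $\partial\mu$. The trunks of two sides in one cell are within $O(m^2\delta)$ of each other. Also, the trunks from at most $\delta^{-C}$ cells meet a given unit ball. So (R2) shows that the trunks of all sides have congestion at most
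\begin{equation}\label{alltrunks}
CT\log m+\delta^{-C}.
\end{equation}

We take one ideal hyperbolic triangle for each triangle of the family, and glue without shear. Consecutive triangles of a strip are glued along their common side. Apart from this, we only glue a side in a cell $e$ to a side in $\bar e$. Any such gluing gives an oriented surface. The triangles of its universal cover lift equivariantly to good triangles in $\HH^n$, so that glued sides are $O(\delta)$-close after reversal.

The next lemma shows that these errors grow only polynomially along a fan.

\begin{lemma}[Fan Lemma]\label{fan}
Let $t_1,\dots,t_l$ be consecutive triangles of a fan, with $l\leq m+1$. Let $A_i$ be the flag of $t_i$ at the common vertex. Choose $g_i\in G$ so that $g_i^{-1}A_i=F_\infty$ and $g_i^{-1}t_i$ is $O(\ep)$-close to $(F_\infty,F_0,F_1)$. Then $g_l^{-1}A_1$ is $O(m^3\delta)$-close to $F_\infty$. Moreover, no fan closes up after at most $m$ triangles.
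\end{lemma}
\begin{proof}
Let $Q$ be the stabilizer of $F_\infty$, and number the triangles counterclockwise along the real axis. By the gluing rule, $g_i^{-1}g_{i+1}=q_ih_i$. Here $h_i$ is $O(\delta)$-close to $1$, and $q_i\in Q$ has translation part $\ee+O(\ep)$. A product of at most $m$ of the $q_i$ has translation part of size at most $2m$, so its adjoint action has norm $O(m^2)$. Moving all the $h_i$ to the right gives
\[g_1^{-1}g_l=qh,\qquad q=q_1\cdots q_{l-1},\qquad d(h,1)\leq Cm^3\delta.\]
Thus $g_l^{-1}A_1=h^{-1}F_\infty$, which is the first assertion.

Suppose that the fan closes up after $l-1\geq1$ triangles. Then we may take $g_l=\gamma g_1$ with $\gamma\in\Gamma$. Consider the point at height $m\ep^{-2}$ above the origin. The element $q$ moves it by $O(\ep^2)$, and $h$ moves it by $O(m^4\ep^{-2}\delta)=O(\ep^2)$. By \eqref{standing}, $\gamma=1$, so $qh=1$. But the rotation parts of the $q_i$ fix $\ee$. Hence the translation part of $q$ has $\ee$-component at least $(l-1)/2$, a contradiction.
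\end{proof}

\subsection{The Cutting Lemma}
\begin{lemma}[Cutting Lemma]\label{cut}
For suitable $a$ and $b$, we can glue the triangles and then cut along some edges so that the resulting surface $S$ has the following properties.
\begin{enumerate}
\item Every fan has at most $m$ triangles.
\item No triangle has two boundary sides. Among any three consecutive triangles on a reduced path in the dual graph, at least one has no boundary side.
\item The trunks of the boundary sides have congestion at most $K\ep^{10}$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Gluing.} By (R2), the numbers of sides in $e$ and $\bar e$ differ by $O(\Lambda)$. The gluings inside the strips do not change this difference. We leave the surplus unglued, in the following way.

For each surplus side needed in a cell, take a free triangle with a side in that cell, and leave this side unglued. Call the triangle a \emph{root}. Glue new free triangles to its other two sides, then new ones to their remaining sides, and so on for four generations. We never use a triangle twice.

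This is possible for large $b$. Indeed, a used triangle with a side in a given cell belongs to a tree whose root is at bounded distance from that cell. There are at most $\delta^{-C}$ such triangles, while (R3) provides $K\delta^C$ sides. After all the trees are built, the remaining sides in $e$ and $\bar e$ are equal in number. Glue them arbitrarily.

\textbf{Cutting.} Call a glued edge \emph{eligible} if neither of its triangles is a root or is adjacent to a root. Because of the trees, any ten consecutive edges of a fan include an eligible one. Select each eligible edge independently with probability $\kappa$. Cut a selected edge if no other selected edge lies within distance $3$ of it in the dual graph. Each eligible edge is cut with probability at least $\kappa/2$.

Consider $m$ consecutive glued edges of a fan. By Lemma \ref{fan} they do not wrap around a closed fan, so each edge occurs at most twice among them. They therefore include $cm$ eligible edges that are far enough apart to be cut independently. The probability that none is cut is at most $e^{-c\kappa m}\leq e^{-c\ep^{-2}}$. There are at most $e^{2/\ep}$ such sequences of edges. So (1) holds with probability close to $1$.

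By construction, triangles that belong to different cut edges or surplus sides are distinct and not adjacent. Thus (2) could fail only if a triangle were glued to itself, or if two triangles were glued along all three sides. Either case gives a closed fan with at most six triangles, which Lemma \ref{fan} excludes.

The trunks of the surplus sides have congestion at most $\delta^{-C}$. Apply Lemma \ref{random} to the selected edges, using \eqref{alltrunks}. With probability close to $1$, the trunks of all boundary sides have congestion at most
\[C\kappa T\log m+\delta^{-C}\leq CK\ep^{a-C_1-1}+\delta^{-C}.\]
This is at most $K\ep^{10}$ if $a\geq C_1+12$ and $b$ is large.
\end{proof}

\section{Proof of the Almost Closed Surface Theorem}
In this section we pass to the convex core of $S$, attach the wheels, and count the strips that survive. The constants $a$ and $b$ are now fixed.

\subsection{The field}
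For each fan of $S$, take the flag of its first triangle, and use it at that vertex in all triangles of the fan. By Lemmas \ref{fan} and \ref{cut}(1), each flag changes by $O(m^3\delta)$ in the frame of its triangle. So the new triples are good triangles with $2\ep$ in place of $\ep$. Lemma \ref{pleat} gives a $C_0\ep$-flat field on $S$.

A boundary side of $S$ has its own trunk in $S$: the segment of length $4\log m$ centered where the two Ford horodiscs touch. The positions of its points are within $O(\ep+m^5\delta)$ of the trunk in $M$ defined earlier. By Lemma \ref{cut}(3), the positions of the boundary trunks of $S$ have congestion at most $CK\ep^{10}$.

\subsection{The Core Lemma}
By Lemma \ref{cut}(2), each component of the dual graph has all degrees at least $2$ and some degree equal to $3$. So its fundamental group is free of rank at least $2$. This group has no parabolic elements, since all fans are finite. The convex core $S_0\subset S$ is therefore a compact surface with geodesic boundary. Its boundary curves have length at least $\ell_0>1$.

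\begin{lemma}[Core Lemma]\label{core}
Every point of $\partial S_0$ is within bounded distance, in $S$, of the trunk of a boundary side.
\end{lemma}
\begin{proof}
We work in the universal cover $\widetilde S\subset\HH^2$ of a component. Starting at any triangle, extend a reduced path in the dual tree in both directions. Whenever there is a choice, turn in the direction opposite to the previous turn. By Lemma \ref{cut}(2), the runs of equal turns have bounded length. The geodesic that crosses these triangles passes within bounded distance of their centers, and its endpoints are limit points. So the center of every triangle is within bounded distance of the core.

Next let $p'$ be a point whose ball of radius $2$ lies in $\widetilde S$. We claim that $p'$ is within bounded distance of the core. This is clear if $p'$ is near the center of its triangle. Otherwise put a vertex of that triangle at $\infty$, so that $p'=(s,h)$ with $h\geq2$. The points $(s\pm h,h)$ lie in $\widetilde S$. Hence the fan contains triangles whose centers are a bounded distance from $(s\pm h,1)$. The geodesic joining these two centers passes within bounded distance of $p'$. The claim follows from the convexity of the core.

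Now let $p$ lie on the boundary of the core. Move from $p$ along the outward normal by a sufficiently large bounded distance. By the claim, the ball of radius $2$ about the new point is not contained in $\widetilde S$. So $p$ is within bounded distance of a point $p''$ on a boundary side.

Put either endpoint of that side at $\infty$. The limit set then lies in an interval of length at most $m$, so the core has height at most $m$. Thus $p''$ has height at most $Cm\leq m^2$. As this holds for both endpoints, $p''$ lies on the trunk.
\end{proof}

\subsection{Proof of Theorem \ref{almost}}
Apply Lemma \ref{wheel} to $S_0$ to obtain $W$. This gives property (2).

We first bound the number of marks near a point of $M$. In the universal cover, the boundary lines of the core bound disjoint half-planes. So boundedly many of them meet a ball of bounded radius, and such a ball contains boundedly many marks. By Lemma \ref{core}, each mark is within bounded distance of a unit segment of a boundary trunk. The pleated map does not increase distances. Hence at most $CK\ep^{10}$ marks have their position in any ball of bounded radius. By Lemma \ref{wheel}(2c),
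\begin{equation}\label{Ny}
N_y\leq CK\ep^{10}\leq K/4\qquad\text{for every }y\in\mathcal Y.
\end{equation}
It also follows that there are at most $V\ep^{-C}$ marks in all. By (R2), there are at most $V\ep^{-C}$ triangles. This proves property (1).

Call a strip \emph{spoiled} if the center of one of its triangles is within distance $C_2$, in $S$, of a boundary trunk. Here $C_2=C_2(n)$ is large compared with the bound in Lemma \ref{core}. A spoiled strip of kind $(y,\theta)$ yields a unit segment of a boundary trunk whose position is a bounded distance from the image of $y$. Each point of $S$ is within bounded distance of only boundedly many centers. The image of $y$ is covered by $O(\Lambda)$ unit balls. So the number of spoiled strips of each kind is at most
\[C\Lambda K\ep^{10}\leq K/4.\]
By (R1), at least $K/4$ strips of each kind are not spoiled.

In a strip that is not spoiled, no edge has been cut. Its axis is a simple closed geodesic of length $\Lambda$, and so it lies in $S_0$. The axis has a collar of width $c$ inside the strip. By Lemma \ref{core} and the choice of $C_2$, this collar misses $\partial S_0$. Different strips give disjoint collars.

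Finally, the axis crosses the $i$th triangle of the strip at bounded distance from its center. The flags of this triangle are $O(\ep)$-close to the model flags moved by $\tilde y(s_i)a_{-s_i}$. So the axis follows $yk_\theta$. Together with \eqref{Ny}, this proves property (3). \qed

\end{document}
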